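\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}

\title[Relaxation times of random outerplanar graphs]
{Relaxation times of random outerplanar graphs and a conjecture of Aldous}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the flip walk on the triangulations of a convex $n$-gon,
that is, on the maximal outerplanar graphs with a given Hamilton cycle,
has relaxation time at least $n^{z-o(1)}$, where $z\approx 1.7387$ is
determined by an explicit equation in the Gamma function. This disproves
the conjecture of Aldous that the relaxation time is of order $n^{3/2}$.
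Corresponding bounds are obtained for edge insertions and deletions in
2-connected outerplanar graphs and for nearest neighbour interchanges in
cladograms.
\end{abstract}

\maketitle

\section{Introduction}

A dissection of a convex polygon is a graph made of the sides of the
polygon and a set of non-crossing chords. It is a triangulation if all
its bounded faces are triangles. A 2-connected outerplanar graph has
exactly one Hamilton cycle, and drawing this cycle as a convex polygon
turns the graph into a dissection. The maximal outerplanar graphs
correspond to the triangulations.

Both families carry a natural Markov chain. In the \emph{flip walk} on
triangulations, a uniformly chosen chord is replaced by the other
diagonal of the quadrilateral around it. In the \emph{edge chain} on
dissections, a pair of vertices is chosen uniformly, and the edge
between them is inserted or deleted if the graph remains 2-connected and
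outerplanar. This is the restriction of the chain proposed for planar
graphs by Denise, Vasconcellos and Welsh~\cite{DVW}. Both chains preserve
the Hamilton cycle, which we regard as fixed, and are reversible for the
uniform distribution. The \emph{relaxation time} of a reversible chain
is $\trel=1/(1-\lambda_2)$, where $\lambda_2$ is the second largest
eigenvalue. The mixing time in total variation is at least
$(\trel-1)\log 2$; see~\cite[Chapter 12]{LP}.

The stationary distributions are well understood. Dissections were
analyzed by Flajolet and Noy~\cite{FN}. Bodirsky, Gim\'enez, Kang and
Noy~\cite{BGKN} used their generating function to count outerplanar
graphs and to derive limit laws, and an exact sampler is given
in~\cite{BK}. How long local moves take to reach these distributions
has been a harder question. Aldous~\cite{aldous} conjectured that the
flip walk on the $n$-gon has relaxation time of order $n^{3/2}$. Molloy,
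Reed and Steiger~\cite{MRS} proved a lower bound of this order, together
with a polynomial upper bound. The upper bound on the mixing time was
lowered to $O(n^5\log n)$ by McShine and Tetali~\cite{MT}, to
$O(n^3\log^3 n)$ by Eppstein and Frishberg~\cite{EF}, and recently to
$n^2(\log n)^{O(1)}$ by Alev, Frishberg, Sarantis and
Tetali~\cite{AFST}. As far as we know, the lower bound has not been
improved. It is shown in~\cite{EF} that the conductance is $n^{-3/2}$ up
to a logarithmic factor, so no estimate of a single bottleneck can give
a larger exponent.

Our main result is that the conjecture fails by a power of $n$. Let
$\xi_0\approx 0.36936$ be the unique root in $(1/4,1/2)$ of
\begin{equation}\label{eq:xi}
 \Gamma\!\left(\tfrac14+\xi\right)\Gamma\!\left(\tfrac14-\xi\right)
 =-\Gamma\!\left(\tfrac14\right)^2 .
\end{equation}
In Section~\ref{sec:outer} we prove that the flip walk satisfies
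$$
 \trel\ge n^{z-o(1)},\qquad z=1+2\xi_0\approx 1.7387 .
$$
The edge chain examines a given chord less often, by a factor of order
$n$, and for it we obtain
$$
 \trel\ge n^{z+1-o(1)} .
$$
This remains true when the edges have any fixed positive weight. In
Section~\ref{sec:clad} we prove the bound $n^{z-o(1)}$ for nearest
neighbour interchanges in cladograms, the non-planar analogue of the
flip walk.

The proofs exhibit a parameter that changes very slowly. In
Section~\ref{sec:count} we record the positions of the chords separating
two sides of the polygon. They form a renewal set $Z$ with about
$n^{1/2}$ points, and a move deletes at most one of them. The parameter,
defined in Section~\ref{sec:hit}, is the probability that the middle
third of $Z$ is hit by an auxiliary renewal set $W$ with about $n^{3/4}$
points. The effect of deleting a point is the probability that it is the
only point hit. The \emph{square} of this effect therefore involves two
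independent copies of $W$. In Section~\ref{sec:inter} we show that $Z$
avoids two copies over a distance $k$ with probability at most
$k^{-\xi_0+o(1)}$. For one copy the exponent is $1/4$, which would give
back the bound $n^{3/2}$.

We rely on singularity analysis~\cite{FS}, on the classical
representation of log-convex renewal sequences by random cutouts
(see~\cite{kendall,FFS}), and on standard properties of squared Bessel
processes~\cite[Chapter XI]{RY}. Throughout, $C$ and $\delta$ are
positive constants that may change from line to line. They may depend on
fixed parameters, but not on the size of the polygon. We write
$A\asymp B$ if $\delta B\le A\le CB$.

\section{Counting dissections along a path}\label{sec:count}

We treat two models together. The first is the uniform triangulation of
the $n$-gon; in this case we set $y=1$ and $\phi(t)=t^2$. The second is
the dissection of the $n$-gon drawn with probability proportional to
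$y^{\text{number of edges}}$, where $y>0$ is fixed; in this case we set
$\phi(t)=yt^2/(1-t)$. By Euler's formula we may equally give weight $y$
to each bounded face, and we do so.

Let $d_m$ be the total weight for a polygon with $m+1$ sides, with
$d_1=1$, and let $D(x)=\sum d_mx^m$. Removing the face next to a fixed
side, as in~\cite{FN} and~\cite[Section 5]{BGKN}, gives $D=x+\phi(D)$.
Thus in the two models we have, respectively,
$$
 D(x)=\frac{1-\sqrt{1-4x}}{2},\qquad
 D(x)=\frac{1+x-\sqrt{1-2(1+2y)x+x^2}}{2(1+y)} .
$$
Each function has a unique dominant singularity $R$, of square-root
type. By singularity analysis, $R^mm^{3/2}d_m$ has a full asymptotic
expansion in powers of $1/m$ with a positive constant term. In
particular
\begin{equation}\label{eq:dm}
 d_m\asymp R^{-m}m^{-3/2}.
\end{equation}

A random set $U$ of non-negative integers containing $0$ is a
\emph{renewal set} with sequence $(u_t)$, where $u_0=1$, if
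\begin{equation}\label{eq:renewal}
 \PP(t_1,\dots,t_k\in U)=\prod_{i=1}^k u_{t_i-t_{i-1}}
 \qquad\text{whenever } 0=t_0<t_1<\dots<t_k .
\end{equation}
By inclusion-exclusion these probabilities determine the law of $U$. The
partial sums of independent, identically distributed positive integers
form a renewal set. A \emph{bridge} of length $N$ is the set
$U\cap[0,N]$ conditioned on $N\in U$.

The following facts are immediate from (\ref{eq:renewal}). The law of a
bridge is invariant under $t\mapsto N-t$. Conditioned on containing $k$,
a renewal set splits at $k$ into a bridge and an independent translated
copy of itself. In the same way, a bridge splits into two independent
bridges.

We call a renewal set \emph{regular} if all the $u_t$ are positive and
\begin{equation}\label{eq:regular}
 u_t=\kappa_0t^{-1/2}\left(1+\kappa_1t^{-1}+\kappa_2t^{-2}+O(t^{-3})\right),
 \qquad \kappa_0>0 .
\end{equation}

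Now put $N=n-2$ and fix a side $e$ of the $n$-gon. A second side $e_p$
is specified by the numbers $p$ and $q=N-p$ of sides on the left and
right arcs between $e$ and $e_p$. Number the vertices of these arcs
$0,\dots,p$ and $0,\dots,q$, starting at $e$. An edge joining the left
vertex $i$ to the right vertex $j$ has \emph{level} $i+j$. For a
dissection $G$, let $Z_p(G)$ be the set of levels of the edges between
the two arcs. These edges do not cross, so their levels are distinct.
The sides $e$ and $e_p$ have levels $0$ and $N$.

\begin{lemma}\label{le:law}
Let $G$ be drawn from either model, and let $p$ be independent of $G$
and uniform in $\{0,\dots,N\}$. Then $Z_p(G)$ is a bridge of length $N$
of a regular renewal set, whose law does not depend on $N$.
\end{lemma}

\begin{proof}
Two consecutive edges between the arcs lie on a common face. Every other
edge of this face is a side of the polygon or has a dissection attached
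to it. The generating function of such a face with its attachments is
$\phi'(D(x))$, where $x$ marks the difference between the two levels. A
pair $(G,p)$ is an arbitrary sequence of these objects with total size
$N$.

Since $D'=1/(1-\phi'(D))$ tends to infinity at $R$, the numbers
$\pi_j=R^j[x^j]\phi'(D(x))$, for $j\ge1$, add up to $1$. The probability
that $Z_p(G)$ has successive gaps $j_1,\dots,j_k$, with sum $N$, is
proportional to $\pi_{j_1}\cdots\pi_{j_k}$. Hence $Z_p(G)$ is a bridge
for the sequence
$$
 u_t=R^t[x^t]D'(x)=(t+1)R^td_{t+1},
$$
which is positive and satisfies (\ref{eq:regular}).
\end{proof}

\begin{lemma}\label{le:gap}
For every $\epsilon\in(0,1/2)$ there is $\delta>0$ such that, if $N$ is
large and $\epsilon N\le p\le(1-\epsilon)N$, then
$$
 \PP\bigl(Z_p(G)\cap[N/3,2N/3]=\emptyset\bigr)\ge\delta .
$$
\end{lemma}

\begin{proof}
By symmetry we may assume $q\le N/2$. Consider the triangles with left
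vertices $i,i'$ and right vertex $j$ such that
$$
 i\le N/20,\qquad i'\ge p-N/20,\qquad |j-q/2|\le\epsilon N/100 .
$$
There are at least $\delta N^3$ of them. If one of them is a face, then
$i+j<N/3$ and $i'+j>2N/3$ are consecutive elements of $Z_p(G)$. In
particular, at most one of them is a face. A triangle that divides the
boundary into arcs with $m_1,m_2,m_3$ sides is a face with probability
$y\,d_{m_1}d_{m_2}d_{m_3}/d_{n-1}$. By (\ref{eq:dm}) this is at least
$\delta N^{-3}$, and summing over the triangles gives the result.
\end{proof}

\section{Intersections of renewal sets}\label{sec:inter}

In this section we bound the probability that a regular renewal set
avoids two independent auxiliary sets. We first compare it with a set
that can be embedded in a diffusion.

Call a renewal set \emph{log-convex} if its ratios $r_k=u_k/u_{k-1}$ are
positive, non-decreasing and tend to $1$. We say that a random set
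\emph{dominates} another if they can be coupled so that the first
contains the second.

\begin{lemma}\label{le:cut}
Every positive non-decreasing sequence $(r_k)_{k\ge1}$ with limit $1$ is
the sequence of ratios of a renewal set $U$. This set dominates every
log-convex renewal set whose ratios are at most $r_k$ for all $k$.
Moreover, its bridge of length $m$ dominates $U\cap[0,m]$.
\end{lemma}

\begin{proof}
Take independent non-negative integers $\ell_1,\ell_2,\dots$ with
$\PP(\ell_s<k)=r_k$. Let $U$ consist of the non-negative integers lying
in none of the intervals $[s,s+\ell_s)$. Then $k\in U$ if and only if
$\ell_s<k-s+1$ for $1\le s\le k$, an event of probability
$r_1\cdots r_k$. For several points $t_i$, the only effective condition
on $\ell_s$ comes from the first $t_i\ge s$, and (\ref{eq:renewal})
follows.

Increasing the ratios makes the $\ell_s$ stochastically smaller.
Conditioning on $m\in U$ has the same effect, and keeps them
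independent.
\end{proof}

For $a>0$ and $c\ge1$, let $\cR(a,c)$ denote the renewal set with
sequence $(1+ck)^{-a}$. It is log-convex.

\begin{lemma}\label{le:sub}
Let $Z$ be a regular renewal set and let $a>1/2$. There are a positive
integer $L$ and $c\ge1$ such that the renewal set $U=\{k:Lk\in Z\}$ is
log-convex and dominates $\cR(a,c)$.
\end{lemma}

\begin{proof}
Fix $a'\in(1/2,a)$. By (\ref{eq:regular}) there is a constant $\kappa$
such that
$$
 \log(u_t/u_{t-1})=-\frac1{2t}+\frac{\kappa}{t^2}+O(t^{-3}).
$$
Hence we can choose $L$ so that $u_L\le2^{-a'}$ and so that, for $t>L$,
the ratio $u_t/u_{t-1}$ is increasing and at least $(1-1/t)^{a'}$. The
ratios of $U$ are $r_k=u_{Lk}/u_{L(k-1)}$. For $k\ge2$ they increase to
$1$ and satisfy $r_k\ge(1-1/k)^{a'}$. Also $r_1=u_L\le r_2$, so $U$ is
log-convex.

Choose $c\ge1$ with $(1+c)^{-a}\le r_1$ and $ac/(c+1)\ge a'$. For
$k\ge2$,
$$
 a\log\frac{1+ck}{1+c(k-1)}=a\int_{k-1}^k\frac{ds}{s+1/c}
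 \ge a'\int_{k-1}^k\frac{ds}{s}\ge-\log r_k .
$$
Thus the ratios of $\cR(a,c)$ are at most those of $U$, and
Lemma~\ref{le:cut} applies.
\end{proof}

By the \emph{diffusion with parameter $a$} we mean the non-negative
solution of $dX_t=\sqrt{2X_t}\,dB_t+a\,dt$, whose generator is
$x\partial_x^2+a\partial_x$. It is a squared Bessel process of dimension
$2a$ run at half speed. We use the following facts
from~\cite[Chapter XI]{RY}. The process is continuous and strong Markov.
The rescaled process $X_{\lambda t}/\lambda$ is a diffusion with the
same parameter. Parameters add under independent sums. Finally,
\begin{equation}\label{eq:laplace}
 \EE_x\,e^{-\lambda X_t}=(1+\lambda t)^{-a}
 \exp\left(-\frac{\lambda x}{1+\lambda t}\right).
\end{equation}
If $\gamma_a$ denotes the Gamma density with shape $a$ and scale $1$,
then (\ref{eq:laplace}) shows that the transition density in unit time
is
\begin{equation}\label{eq:density}
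 k_a(x,x')=\sum_{j\ge0}e^{-x}\frac{x^j}{j!}\,\gamma_{a+j}(x').
\end{equation}

Let $V=(X,Y,Y')$ consist of three independent diffusions with parameters
$a$, $1/4$ and $1/4$. Write $|v|$ for the sum of the coordinates of
$v\in[0,\infty)^3$. Let $\sigma$ be the first time at which $V$ lies on
one of the two \emph{axes} $\{X=Y=0\}$ and $\{X=Y'=0\}$.

Before estimating $\sigma$ we check the definition of $\xi_0$. With
$s=\xi-1/4$, the left side of (\ref{eq:xi}) is
$-\Gamma(1/2+s)\Gamma(1-s)/s$. The product $\Gamma(1/2+s)\Gamma(1-s)$ is
log-convex and symmetric about $s=1/4$, so it decreases on $(0,1/4)$.
Hence, as $\xi$ goes from $1/4$ to $1/2$, the left side increases from
$-\infty$ to $-4\Gamma(3/4)^2\approx-6.01$. The right side is
approximately $-13.145$, so there is exactly one root. At $\xi=0.369$
the left side is approximately $-13.188$, which shows that
$\xi_0>0.369$.

\begin{lemma}\label{le:harm}
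Let $1/4<\xi<\xi_0$ and $0<\eta<\xi$, and let $a\in(1/2,3/4)$ be close
enough to $1/2$. There is a continuous function $h$ on $[0,\infty)^3$,
homogeneous of degree $\xi$, such that for every $v$
$$
 \delta|v|^\xi\le h(v)\le2|v|^\xi,\qquad
 \EE_v\,\sigma^\eta\le C|v|^\eta,\qquad
 \EE_v\,h(V_\sigma)\le h(v).
$$
\end{lemma}

\begin{proof}
The sum $S=|V|$ is a diffusion with parameter $b=a+1/2$. The
hypergeometric function
$$
 g(w)=\sum_{j\ge0}\frac{(-\xi)_j\,(\xi+b-1)_j}{(1/4)_j\;j!}\,w^j
$$
satisfies
\begin{equation}\label{eq:ode}
 w(1-w)g''+\left(\tfrac14-bw\right)g'+\xi(\xi+b-1)g=0 .
\end{equation}
Since $a<3/4$, Gauss's summation theorem~\cite[Theorem 2.2.2]{AAR} shows
that the series converges at $1$, with
$$
 g(1)=\frac{\Gamma(1/4)\,\Gamma(3/4-a)}{\Gamma(1/4+\xi)\,\Gamma(3/4-a-\xi)} .
$$
For $a=1/2$ this number lies in $(-1,0)$, because $1/4<\xi<\xi_0$. We
take $a$ so close to $1/2$ that $g(1)>-1$.

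Set $h(0)=0$ and, for $v=(v_1,v_2,v_3)\ne0$,
$$
 h(v)=|v|^\xi\bigl(g(v_2/|v|)+g(v_3/|v|)\bigr).
$$
All coefficients of $g$ after the constant term are negative. Hence
$1-(1-g(1))w\le g(w)\le1$ on $[0,1]$. As $v_2+v_3\le|v|$, we obtain
$$
 (1+g(1))\,|v|^\xi\le h(v)\le2|v|^\xi .
$$

The processes $Y$ and $X+Y'$ are independent diffusions with parameters
$1/4$ and $b-1/4$. In the coordinates $s=S$ and $w=Y/S$ their joint
generator is
$$
 s\partial_s^2+b\partial_s+\frac1s\left(w(1-w)\partial_w^2
 +\left(\tfrac14-bw\right)\partial_w\right),
$$
as the chain rule shows (this is the skew product with a Jacobi
diffusion; see~\cite{WY}). By (\ref{eq:ode}) it annihilates
$s^\xi g(w)$ for $w<1$. The same holds with $Y$ and $Y'$ exchanged.
Since $g$ is analytic for $|w|<1$, the function $h$ extends smoothly to
a neighbourhood of every point of $[0,\infty)^3$ off the two axes. By
It\^o's formula, $h(V_t)$ is a local martingale before time $\sigma$. By
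continuity and Fatou's lemma, $h(V_{t\wedge\sigma})$ is a non-negative
supermartingale.

Suppose that $|v|=1$. By the maximal inequality, $S$ reaches $M$ before
time $\sigma$ with probability at most $CM^{-\xi}$. Given the past at
time $t$, the variable $S_{t+M}/M$ has a mixture of Gamma laws with
shape larger than $1$. So it is less than $1$ with probability at most
$1-e^{-1}$. Therefore
$$
 \PP_v(\sigma>jM)\le CM^{-\xi}+(1-e^{-1})^j .
$$
Taking $j=\lceil10\log t\rceil$ and $M=t/j$ gives
$\PP_v(\sigma>t)=O(t^{-\xi}\log t)$, uniformly in $v$. Thus
$\EE_v\sigma^\eta\le C$, and the bound for general $v$ follows by
scaling. In particular $\sigma$ is finite, and the last inequality
follows by optional stopping.
\end{proof}

\begin{theorem}\label{th:avoid}
Let $Z$ be a regular renewal set and let $0<\eta<\xi_0$. There are $L$
and $c$ such that $U=\{k:Lk\in Z\}$ is log-convex and the following
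holds. If $W$ and $W'$ are copies of $\cR(1/4,c)$, and $U,W,W'$ are
independent, then for all $k\ge0$
$$
 \PP\bigl(U\cap(W\cup W')\cap[1,k]=\emptyset\bigr)\le C(1+k)^{-\eta}.
$$
\end{theorem}

\begin{proof}
Choose $\xi$ with $\max(\eta,1/4)<\xi<\xi_0$. Then take $a$ and $h$ from
Lemma~\ref{le:harm}, and $L$ and $c$ from Lemma~\ref{le:sub}. By
domination we may replace $U$ with $\cR(a,c)$. Let $\tau$ be the least
positive element of $U\cap(W\cup W')$. It is enough to prove that
$\EE\tau^\eta<\infty$.

We first construct the three sets from $V$. Let $X_0$ have density
$\gamma_a$. For each $k\ge1$, use an independent coin, tossed at time
$ck$, to put $k$ into $U$ with probability
$$
 e^{-x}\gamma_a(x')/k_a(x,x'),\qquad
 \text{where } x=X_{ck-1},\quad x'=X_{ck}.
$$
This is at most $1$ by (\ref{eq:density}). Given the past at time
$ck-1$, the event $k\in U$ has probability $\exp(-X_{ck-1})$, and on
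this event $X_{ck}$ has density $\gamma_a$. So the construction starts
afresh at each element of $U$, and $U$, with $0$ included, is a renewal
set. We may regard $X$ as started from $0$ at time $-1$. Then
(\ref{eq:laplace}) gives $\PP(k\in U)=(1+ck)^{-a}$, as required.
Construct $W$ from $Y$ and $W'$ from $Y'$ in the same way. The process
$V$ remains strong Markov when the coins already tossed are added to its
filtration.

Next we divide time into rounds. Put $t_0=0$. Let $\sigma_j$ be the
first time, not before $t_j$, at which $V$ is on one of the two axes.
Let $k_j$ be the least integer with $ck_j-1\ge\sigma_j$, and put
$t_{j+1}=ck_j$. Then $k_j\ge1$ and $1\le t_{j+1}-\sigma_j\le c+1$. Round
$j$ \emph{succeeds} if $k_j\in U\cap(W\cup W')$.

Condition on the past at time $\sigma_j$, and write $v=V_{\sigma_j}$.
One of the diffusions $X+Y$ and $X+Y'$ is then at $0$, and its parameter
is $a+1/4<1$. By (\ref{eq:laplace}) with $\lambda=1$, the round succeeds
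with probability at least $\theta=1/(1+c)$.

We also need to control $h$ during the rest of the round. For $v\ne0$ on
the axes, $\hat v=v/|v|$ is one of two points, and scaling gives
$$
 \EE_v|h(V_t)-h(v)|=|v|^\xi\,\EE_{\hat v}|h(V_{t/|v|})-h(\hat v)| .
$$
By dominated convergence, the last expectation tends to $0$ as
$|v|\to\infty$, uniformly for $t\le c+1$. For bounded $v$ the left side
is bounded. Since $h(v)\ge\delta|v|^\xi$, the left side is at most
$\theta h(v)/2+C$ for all $v$ on the axes and all $t\le c+1$.
Consequently, given the past at time $\sigma_j$,
\begin{equation}\label{eq:round}
 \EE\bigl[h(V_{t_{j+1}});\ \text{round $j$ fails}\bigr]
 \le(1-\theta/2)\,h(V_{\sigma_j})+C .
\end{equation}

Let $A_j$ be the event that rounds $0,\dots,j-1$ all fail. It is
determined at time $t_j$, and $\PP(A_j)\le(1-\theta)^j$. Put
$\mu_j=\EE[h(V_{t_j});A_j]$. Then $\mu_0$ is finite, and
Lemma~\ref{le:harm} and (\ref{eq:round}) give
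$$
 \mu_{j+1}\le(1-\theta/2)\mu_j+C(1-\theta)^j .
$$
Hence $\sum\mu_j<\infty$. Finally,
$c\tau\le\sum_j\mathbf 1_{A_j}(t_{j+1}-t_j)$. The function
$t\mapsto t^\eta$ is subadditive, and $|v|^\eta\le C(1+h(v))$. So
Lemma~\ref{le:harm} yields
$$
 \EE(c\tau)^\eta\le\sum_j\EE\bigl[(\sigma_j-t_j+c+1)^\eta;A_j\bigr]
 \le C\sum_j\bigl(\mu_j+\PP(A_j)\bigr)<\infty .
$$
\end{proof}

\section{The hitting probability}\label{sec:hit}

We can now define the slow parameter. For a function $f$ on sets of
integers, write
$$
 \nabla_if(Z)=f(Z)-f(Z\setminus\{i\}).
$$
We say that $f$ is increasing if $Z\subseteq Z'$ implies
$f(Z)\le f(Z')$.

\begin{theorem}\label{th:f}
Fix a regular renewal set and $0<\eta<\xi_0$. For all large $N$ there is
an increasing function $f$, with values in $[0,1]$, which vanishes on
the sets disjoint from $[N/3,2N/3]$ and for which the bridge $Z$ of
length $N$ satisfies
$$
 \EE f(Z)\ge\delta,\qquad
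 \EE\sum_{i\in Z}\bigl(\nabla_if(Z)\bigr)^2\le CN^{-2\eta}.
$$
\end{theorem}

\begin{proof}
Take $L$ and $c$ from Theorem~\ref{th:avoid}. Let $W$ and $W'$ be copies
of $\cR(1/4,c)$, independent of each other and of $Z$, and put
$w_k=(1+ck)^{-1/4}$. Let $J$ be the set of integers $k$ with
$N/3\le Lk\le2N/3$. For a fixed set $Z$, write $U=\{k:Lk\in Z\}$ and
define
$$
 f(Z)=\PP_W(U\cap W\cap J\ne\emptyset),
$$
where only $W$ is random. This function is increasing and vanishes on
the stated sets.

For the first inequality, let $Z$ be the bridge and put
$H=|U\cap W\cap J|$. By (\ref{eq:renewal}) and (\ref{eq:regular}),
$$
 \EE H=\sum_{k\in J}\frac{u_{Lk}\,u_{N-Lk}}{u_N}\,w_k\asymp N^{1/4}
$$
and
$$
 \EE H^2\le2\sum_{\substack{k,l\in J\\k\le l}}
 \frac{u_{Lk}\,u_{L(l-k)}\,u_{N-Ll}}{u_N}\,w_kw_{l-k}
 \le CN^{-3/4}\sum_{\substack{k,l\in J\\k\le l}}(1+l-k)^{-3/4}
 \le CN^{1/2}.
$$
Hence $\EE f(Z)=\PP(H>0)\ge(\EE H)^2/\EE H^2\ge\delta$.

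For the second inequality, we first adjust the length of the bridge. Let
$m=\lceil N/L\rceil$. If $Z^*$ is the unconditioned renewal set and
$\Psi\ge0$ is a function of $Z^*\cap[0,N]$, then
$$
 \EE[\Psi;\,Lm\in Z^*]\ge u_{Lm-N}\,\EE[\Psi;\,N\in Z^*].
$$
The quotient $u_{Lm}/(u_Nu_{Lm-N})$ is bounded. So, at the cost of a
constant factor, we may take $Z$ to be the bridge of length $Lm$. Then
$U$ is a bridge of length $m$ of the log-convex set in
Theorem~\ref{th:avoid}.

We have $\nabla_if=0$ unless $i=Lk$ with $k\in J$, and in that case
$\nabla_if(Z)=\PP_W(U\cap W\cap J=\{k\})$. Therefore
\begin{equation}\label{eq:two}
 \EE\bigl(\nabla_{Lk}f(Z)\bigr)^2
 =\PP\bigl(U\cap W\cap J=U\cap W'\cap J=\{k\}\bigr).
\end{equation}
The probability that $k$ belongs to all three sets is
$$
 \frac{u_{Lk}\,u_{L(m-k)}}{u_{Lm}}\,w_k^2\le\frac CN .
$$
Condition on this event. The parts of $U,W,W'$ to the left and to the
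right of $k$ are six independent sets. Read outwards from $k$, each is
either an unconditioned renewal set or a bridge that extends past the
end of $J$. By Lemma~\ref{le:cut}, each of them dominates, within $J$,
the corresponding unconditioned set. The event in (\ref{eq:two})
requires that $U\cap(W\cup W')$ have no point of $J$ on either side of
$k$. Applying Theorem~\ref{th:avoid} on both sides, we bound
(\ref{eq:two}) by
$$
 \frac CN\,(1+k-\min J)^{-\eta}\,(1+\max J-k)^{-\eta}.
$$
Since $\eta<1$, the sum over $k\in J$ is at most $CN^{-2\eta}$.
\end{proof}

\section{Outerplanar graphs}\label{sec:outer}

Let $P$ be the transition matrix of a finite irreducible chain,
reversible with respect to $\pi$. The Dirichlet form of a function $F$
on the states is
$$
 \cE(F)=\frac12\sum_{G,G'}\pi(G)P(G,G')\bigl(F(G)-F(G')\bigr)^2 .
$$
The variational description of $\lambda_2$ (see~\cite[Chapter 13]{LP})
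gives
\begin{equation}\label{eq:poincare}
 \Var_\pi F\le\trel\,\cE(F).
\end{equation}

\begin{lemma}\label{le:dir}
Associate a finite set $Z(G)$ with each state $G$. Suppose that a
transition removes at most one element from this set (it may also add
elements). Suppose also that, from every state, each given element is
removed with probability at most $\rho$. Then for every increasing
function $f$,
$$
 \cE(f\circ Z)\le\rho\,\EE_\pi\sum_{i\in Z}\bigl(\nabla_if(Z)\bigr)^2 .
$$
\end{lemma}

\begin{proof}
By reversibility we may drop the factor $1/2$ in $\cE$ and sum only over
the transitions that decrease $f\circ Z$. Such a transition $G\to G'$
removes some element $i$, and $Z(G')\supseteq Z(G)\setminus\{i\}$. So
the decrease is at most $\nabla_if(Z(G))$.
\end{proof}

\begin{theorem}\label{th:flip}
The flip walk on the triangulations of a convex $n$-gon satisfies
$$
 \trel\ge n^{z-o(1)},
$$
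where $z=1+2\xi_0\approx1.7387$. In particular, its relaxation time and
its mixing time exceed $n^{1.738}$ for all large $n$.
\end{theorem}

\begin{proof}
Fix $0<\eta<\xi_0$. Let $f$ be given by Theorem~\ref{th:f} for the
renewal set of Lemma~\ref{le:law}, with $N=n-2$. Put $F_p(G)=f(Z_p(G))$,
and let $\langle\cdot\rangle$ denote the average over
$p\in\{0,\dots,N\}$.

The level of an edge depends only on its endpoints and on $p$. So an
element leaves $Z_p(G)$ only if the unique chord with that level is
flipped. Lemma~\ref{le:dir} applies with $\rho=1/(n-3)$. Together with
Lemma~\ref{le:law} and Theorem~\ref{th:f}, it gives
\begin{equation}\label{eq:energy}
 \langle\cE(F_p)\rangle\le C\rho\,n^{-2\eta}.
\end{equation}

The same two results give $\langle\EE F_p\rangle\ge\delta_0$ for some
constant $\delta_0\in(0,1]$. Call $p$ \emph{central} if
$\epsilon N\le p\le(1-\epsilon)N$, where $\epsilon=\delta_0/8$. Since
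$0\le F_p\le1$, for large $n$ we have
$\langle\mathbf 1_{p\text{ central}}\,\EE F_p\rangle\ge\delta_0/2$. For
central $p$, Lemma~\ref{le:gap} gives
$$
 \Var F_p\ge\PP(F_p=0)\,(\EE F_p)^2\ge\delta\,(\EE F_p)^2 .
$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:var}
 \langle\Var F_p\rangle\ge\delta .
\end{equation}
Now apply (\ref{eq:poincare}) to each $F_p$ and average over $p$. From
(\ref{eq:energy}) and (\ref{eq:var}) we get
$\trel\ge\delta n^{1+2\eta}$. This holds for every $\eta<\xi_0$, and
$\xi_0>0.369$.
\end{proof}

For the edge chain with weight $y>0$, an admissible insertion is
accepted with probability $\min(1,y)$ and an admissible deletion with
probability $\min(1,1/y)$. The stationary distribution is the second
model of Section~\ref{sec:count}.

\begin{theorem}\label{th:edge}
For every fixed $y>0$, the edge chain with weight $y$ on the 2-connected
outerplanar graphs with $n$ vertices and a given Hamilton cycle
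satisfies
$$
 \trel\ge n^{z+1-o(1)} .
$$
\end{theorem}

\begin{proof}
A step deletes at most one chord, and it deletes a given chord with
probability at most $\rho=1/\binom n2$. Lemmas~\ref{le:law}
and~\ref{le:gap} cover this model too. Hence (\ref{eq:energy}) and
(\ref{eq:var}) hold with the new value of $\rho$, and
$\trel\ge\delta n^{2+2\eta}$ for every $\eta<\xi_0$.
\end{proof}

\section{Cladograms}\label{sec:clad}

The dual of a triangulation is a plane tree whose inner vertices have
degree three. Our argument also applies when the embedding is dropped. A
\emph{cladogram} is a tree with $n$ labelled leaves whose other vertices
are unlabelled and have degree three. A \emph{nearest neighbour
interchange} chooses one of the $n-3$ inner edges uniformly. It then
regroups the four subtrees around this edge into one of the two other
pairings, each with probability $1/2$. The resulting chain is reversible
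for the uniform distribution.

\begin{theorem}\label{th:clad}
The nearest neighbour interchange chain on cladograms with $n$ leaves
satisfies $\trel\ge n^{z-o(1)}$.
\end{theorem}

\begin{proof}
Consider the path from leaf $1$ to leaf $2$. Define the level of one of
its edges as the number of leaves, other than $1$, on the same side of
the edge as $1$. The levels are distinct and form a set
$Z\subseteq[0,N]$, where $N=n-2$.

A cladogram is determined by the sequence of rooted binary trees hanging
from this path. Such trees have exponential generating function
$1-\sqrt{1-2x}$, which equals $1$ at $x=1/2$. As in Lemma~\ref{le:law},
it follows that $Z$ is a bridge of length $N$ for the sequence
$u_t=[x^t](1-x)^{-1/2}$, which is regular. Let $f$ be given by
Theorem~\ref{th:f}.

The gap probabilities are $\pi_j=[x^j](1-\sqrt{1-x})\asymp j^{-3/2}$.
Hence $Z$ misses $[N/3,2N/3]$ with probability
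$$
 \sum_{0\le i<N/3}\ \sum_{2N/3<j\le N}\frac{u_i\,\pi_{j-i}\,u_{N-j}}{u_N}
 \ge\delta .
$$
Since $\EE f(Z)\ge\delta$, we get $\Var f(Z)\ge\delta$.

An interchange preserves the bipartition of the leaves defined by every
edge except the chosen one. So Lemma~\ref{le:dir} applies with
$\rho=1/(n-3)$, and (\ref{eq:poincare}) gives
$\trel\ge\delta n^{1+2\eta}$ for every $\eta<\xi_0$.
\end{proof}

\section{Concluding remarks}

The table collects our lower bounds, each valid for all large $n$.

$$
\begin{tabular}{|l|l|c|}
\hline
Class & Move & Lower bound on $\trel$ \\
\hline
Maximal outerplanar & flip & $n^{1.738}$ \\
2-connected outerplanar & insertion or deletion & $n^{2.738}$ \\
Cladograms & interchange & $n^{1.738}$ \\
\hline
\end{tabular}
$$

\medskip

The slow relaxation is not caused by exceptional states. Our parameters
take values in $[0,1]$ and their average variance is bounded below,
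while a stationary chain satisfies
$\EE(F(G_t)-F(G_0))^2\le2t\,\cE(F)$. So for a random $p$ and a random
initial triangulation, $F_p$ typically changes by $o(1)$ in $n^{1.738}$
flips.

We have not determined the exact order of the relaxation time.
Theorem~\ref{th:flip} and~\cite{AFST} place it between $n^{z-o(1)}$ and
$n^{2+o(1)}$ for the flip walk. We took $W$ to be a renewal set because
this makes the intersection problem explicitly solvable, and we have no
reason to believe that the resulting exponent is optimal.

\end{document}
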